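\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=false]{hyperref}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\gr}{gr}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\Fr}{\mathcal F}
\newcommand{\mm}{\mathfrak m}
\newcommand{\hh}{\mathfrak h}
\newcommand{\LL}{\mathfrak L}
\newcommand{\cupp}{\smallsmile}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

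\title{Infinite class field towers with small class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every prime $p$ we construct number fields $K$ with infinite $p$-class field tower such that every finite layer $L$ has $p$-class number at most $\exp(C(1+\log[L:K])^2)$. The exponent $2$ is optimal among towers whose Galois group has exponential growth. The towers are shown to be infinite by a new criterion in terms of cup products. As consequences, the number of layers of a given degree is quasi-polynomially bounded, and the Golod--Shafarevich criterion fails in every layer.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a number field, $p$ a prime, and $K_\infty$ the maximal unramified pro-$p$ extension of $K$. By a \emph{layer} we mean any finite extension $L/K$ inside $K_\infty$, Galois or not. In this paper we study how small the $p$-class groups of the layers can be when $K_\infty/K$ is infinite.

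Write $h_p(L)$ and $d_p(L)$ for the order and the rank of the $p$-class group of $L$. All layers have the same root discriminant, so Minkowski's bound gives $\log h_p(L)=O([L:K])$. Stark asked whether $d_p(L)$ must be unbounded in an infinite tower, and the Fontaine--Mazur conjecture implies that it is \cite{Boston92}. Hajir \cite{Hajir} found towers with a sequence of layers in which $d_p(L)$ grows linearly with the degree; see also \cite{HM}.

To our knowledge, every published proof that a $p$-class field tower is infinite shows that its Galois group, or a quotient of an open subgroup, satisfies an inequality of Golod--Shafarevich type. This includes the examples obtained from the formulas of Ahlqvist--Carlson for cup products \cite{AC} and Massey products \cite{ACMassey}, and the mild groups of Vogel \cite{Vogel}. Boston \cite{Boston07} conjectured that some layer of an infinite tower always satisfies such an inequality. Strict inequalities of this type force large class groups: by a theorem of Jaikin-Zapirain \cite[Appendix]{ErshovKazhdan}, infinitely many layers then have $d_p(L)\geq\exp((\log[L:K])^\beta)$ for some $\beta>0$.

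Our main result shows that the class groups in an infinite tower can be far smaller.

\begin{customthm}{\ref{thm:main}}
For every prime $p$ there are infinitely many number fields $K$ with the following properties. The group $\Gal(K_\infty/K)$ is infinite and has exponential growth, and there is a constant $C$ such that
\[
  d_p(L)\leq\log_p h_p(L)\leq C\,(1+\log_p[L:K])^2
\]
for every layer $L$.
\end{customthm}

The exponent is sharp. In every tower of exponential growth, and in particular in these, infinitely many layers have $d_p(L)\geq(\log_p[L:K])^{2-\varepsilon}$ (Proposition \ref{prop:sharp}). For an arbitrary infinite tower, the Fontaine--Mazur conjecture excludes the bound $d_p(L)=o(\log[L:K])$ (Remark \ref{rem:FM}).

We need a new way to see that a tower is infinite. The usual criterion asks that there be few relations of degree two. The following one asks instead that the cup products satisfy the equations of a product of matrices.

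\begin{customthm}{\ref{thm:criterion}}
Let $G$ be a finitely presented pro-$p$ group and let $n,g\geq3$. Let $\chi^a_{ij}\in H^1(G,\FF_p)$, for $1\leq a\leq g$ and $1\leq i,j\leq n$ with $i\neq j$, be linearly independent, and put $\chi_{ii}^a=0$. Suppose that
\[
  \sum_{j=1}^n\chi^a_{ij}\cupp\chi^b_{jk}=0\qquad\text{for all }i,k,a,b,
\]
and that $8n^2r(G)\leq g^3$. Then $G$ is infinite and has exponential growth.
\end{customthm}

The proof still uses the Golod--Shafarevich inequality, but applies it to a non-commutative ring over which $G$ has a representation. For the towers of Theorem \ref{thm:main}, this cannot be replaced by the usual argument in any layer.

\begin{customthm}{\ref{thm:GS}}
Let $K$ be as in Theorem \ref{thm:main} and let $H$ be an open subgroup of $\Gal(K_\infty/K)$. Then no quotient of $H$ is a Golod--Shafarevich group, and the Zassenhaus polynomial of every finite presentation of $H$ is positive on $(0,1)$. In particular, $r(H)>d(H)^2/4$.
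\end{customthm}

Thus Boston's conjecture fails for these fields. The fields have very large degree, and we prove nothing about the prime-to-$p$ parts of their class groups.

The proofs borrow from the following sources.
\begin{enumerate}
\item The correspondence between vanishing cup products and unipotent representations goes back to Dwyer \cite{Dwyer}.
\item Controlling relations by choosing tame primes with Chebotarev's theorem is the method of Labute \cite{Labute}, Schmidt \cite{Schmidt} and Ozaki \cite{Ozaki}.
\item The relations we impose are Steinberg relations. Appendix \ref{app:comp} is a non-unital Lie algebra analogue of the finite presentation of Steinberg groups over free algebras \cite{KM}.
\item Bounding open subgroups through graded Lie subalgebras is the method of Lubotzky--Shalev \cite{LS}, and Lemma \ref{lem:words} is a quantitative case of a theorem of Lewin \cite{Lewin}.
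\end{enumerate}

\subsection*{Notation and conventions}
Subgroups of pro-$p$ groups are closed and homomorphisms are continuous. For a finitely generated pro-$p$ group $G$:
\begin{itemize}
\item $d(G)=\dim H^1(G,\FF_p)$ and $r(G)=\dim H^2(G,\FF_p)$;
\item $\Phi(G)$ is the Frattini subgroup, $\gamma_m(G)$ is the lower central series and $D_m(G)$ is the Zassenhaus filtration, with $\gamma_1(G)=D_1(G)=G$;
\item $s_m(G)=\log_p[G:D_m(G)]$ and $\lambda(G)=\limsup s_m(G)^{1/m}$, and $G$ has \emph{exponential growth} if $\lambda(G)>1$;
\item the \emph{Zassenhaus series} of a presentation with $d$ generators is $Z(t)=1-dt+\sum_r t^{\deg r}$, where $\deg r$ is the depth of the relator $r$ in the Zassenhaus filtration of the free group;
\item $G$ is a \emph{Golod--Shafarevich group} if $Z(t)<0$ for some presentation and some $t\in(0,1)$.
\end{itemize}

\section{The cup product criterion}\label{sec:criterion}

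In this section we prove the criterion. We first translate its hypothesis into the existence of a representation modulo terms of degree three. We then lift this representation by imposing the obstructions as relations on the coefficient ring.

\begin{thm}\label{thm:criterion}
Let $G$ be a finitely presented pro-$p$ group and let $n,g\geq3$. Let $\chi^a_{ij}\in H^1(G,\FF_p)$, for $1\leq a\leq g$ and $1\leq i,j\leq n$ with $i\neq j$, be linearly independent, and put $\chi_{ii}^a=0$. Suppose that
\begin{equation}\label{eq:cup}
  \sum_{j=1}^n\chi^a_{ij}\cupp\chi^b_{jk}=0\qquad\text{for all }i,k,a,b,
\end{equation}
and that $8n^2r(G)\leq g^3$. Then $G$ is infinite and has exponential growth.
\end{thm}

Let $B=\FF_p\langle\!\langle X_1,\dots,X_g\rangle\!\rangle$ be the ring of non-commutative power series, with maximal ideal $\mm$. Write $E_{ij}$ for the matrix units and put
\[
  \theta(\gamma)=\sum_{i,j,a}\chi^a_{ij}(\gamma)X_aE_{ij}\in M_n(\mm)\qquad(\gamma\in G).
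\]

\begin{lem}\label{lem:lift}
The equations \eqref{eq:cup} hold if and only if there is a homomorphism $G\to1+M_n(\mm/\mm^3)$ which is congruent to $1+\theta$ modulo $\mm^2$.
\end{lem}

\begin{proof}
Let $\psi$ be a cochain with values in the matrices of homogeneous quadratic polynomials. Then $1+\theta+\psi$ is multiplicative modulo $\mm^3$ exactly when
\[
  \psi(\gamma\gamma')-\psi(\gamma)-\psi(\gamma')=\theta(\gamma)\theta(\gamma').
\]
The coefficient of $X_aX_bE_{ik}$ on the right is the standard cocycle representing the left side of \eqref{eq:cup}.
\end{proof}

We use the Golod--Shafarevich inequality in Vinberg's form \cite{Vinberg}, \cite[\S2]{ErshovSurvey}. Let $A$ be the quotient of $B$ by the closed two-sided ideal generated by $N$ elements of $\mm^3$, and put $a_m=\dim\mm_A^m/\mm_A^{m+1}$. If $t\in(0,1)$ and $1-gt+Nt^3\leq0$, then $\sum a_mt^m$ diverges.

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
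Write $G$ as the quotient of a free pro-$p$ group $\Fr$ by $r(G)$ relators. Lift the homomorphism of Lemma \ref{lem:lift} to $\rho\colon\Fr\to1+M_n(\mm)$. For each relator $r$, the entries of $\rho(r)-1$ lie in $\mm^3$. Let $A$ be the quotient of $B$ by these $N=n^2r(G)$ entries. Then $\rho$ induces a homomorphism
\[
  \rho_A\colon G\to1+M_n(\mm_A).
\]
At $t=2/g$ we have $1-gt+Nt^3\leq0$, so $\sum a_m(2/g)^m$ diverges. Since $a_{m+m'}\leq a_ma_{m'}$, it follows that $a_m\geq(g/2)^m$ for all $m$.

For each word $w$ of length $m\geq1$ and each $i\neq j$, the image of $\rho_A$ contains an element congruent to $1+wE_{ij}$ modulo $\mm_A^{m+1}$. For $m=1$ this is the linear independence of the $\chi^a_{ij}$. For $w=uX_a$, choose $k\neq i,j$ and take the commutator of the elements attached to $uE_{ik}$ and $X_aE_{kj}$.

Hence the image of $G$ modulo $\mm_A^{m+1}$ has order at least $p^{a_m}$. Since $A$ has characteristic $p$, the subgroup $D_{m+1}(G)$ maps trivially to this image. Therefore $s_{m+1}(G)\geq(g/2)^m$.
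\end{proof}

\begin{remark}
Let $G=\Gal(K_\infty/K)$ and $X=\Spec\OO_K$, with $K$ totally imaginary if $p=2$. Then $H^1(G,\FF_p)=H^1(X,\FF_p)$ and $H^2(G,\FF_p)\subseteq H^2(X,\FF_p)$. So the formulas of \cite{AC} can be used to test \eqref{eq:cup} and to bound $r(G)$.
\end{remark}

\section{Punctured curves with prescribed relations}\label{sec:arith}

We now construct Galois groups whose relations have prescribed quadratic parts. The terms of higher degree are not controlled. What matters for Theorem \ref{thm:criterion} is that the total number of relations is linear in the number of prescribed ones.

\begin{prop}\label{prop:realize}
Let $V$ be an $\FF_p$-vector space with basis $e_1,\dots,e_d$. Let $\PP\subseteq(V\setminus\{0\})\times V$ be a set of pairs containing every $(e_j,0)$. There is a number field $F$ and a Galois pro-$p$ extension $\widetilde F/F$, with group $G$, such that the following hold.
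\begin{enumerate}
\item The group $G$ is the quotient of a free pro-$p$ group $\Fr$ with $\Fr/\Phi(\Fr)=V$ by relators
\[
  \tau_v^p,\quad[\tau_v,\sigma_v]\qquad(v\in S).
\]
Here $|S|\leq2p|\PP|+d$, and the set of images of the pairs $(\tau_v,\sigma_v)$ in $V\times V$ is $\PP$.
\item If $K$ is the fixed field of $\Phi(G)$, then $K_\infty=\widetilde F$.
\end{enumerate}
\end{prop}

The proof takes up the rest of this section.

\subsection*{The base field}
For odd $p$, let $F$ be the layer of degree $p^e$ in the cyclotomic $\ZZ_p$-extension of $\QQ$. For $p=2$, let $F=\QQ(\mu_{2^{e+1}})$ with $e\geq1$. The class number of $F$ is prime to $p$ \cite[Theorem 10.4]{Washington}. The dimension $\nu$ of $\OO_F^\times/p$ is $p^e-1$ in the first case and $2^{e-1}$ in the second. Choose $e$ minimal with $\nu\geq2|\PP|$. Then $\nu\leq2p|\PP|$.

Call a finite prime $v$ \emph{admissible} if $Nv\equiv1\pmod p$. For such $v$, the group $F_v^\times/p$ has a basis consisting of a unit $u_v$ and a uniformizer $\pi_v$. A \emph{character} will mean a homomorphism from the id\`ele class group of $F$ to $\FF_p$. For a finite set $T$ of admissible primes, let $E_T$ be the group of $T$-units modulo $p$th powers. We use two standard facts.

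\begin{enumerate}
\item[(a)] Let $T,T'$ be disjoint finite sets of admissible primes. By restriction, the characters unramified outside $T\cup T'$ correspond bijectively to the homomorphisms
\[
  \prod_{v\in T}F_v^\times\times\prod_{v\in T'}\OO_v^\times\to\FF_p
\]
which vanish on the $T$-units. This holds because the class number is prime to $p$ and the archimedean groups $F_v^\times$ are $p$-divisible.
\item[(b)] Let $N_T=F(\mu_p,\sqrt[p]{E_T})$. After choosing an isomorphism $\mu_p\cong\FF_p$, Kummer theory gives $\Gal(N_T/F(\mu_p))=\Hom(E_T,\FF_p)$. Let $q\notin T$ be a prime not above $p$ whose Frobenius in $\Gal(N_T/F)$ is conjugate to $\varphi\in\Hom(E_T,\FF_p)$. Then $q$ is admissible and the kernel of $E_T\to\OO_q^\times/p$ is $\ker\varphi$.
\end{enumerate}

By (b) and Chebotarev's theorem, there is a set $T_0$ of $\nu$ admissible primes such that
\begin{equation}\label{eq:units}
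  \OO_F^\times/p\xrightarrow{\ \sim\ }\prod_{v\in T_0}\OO_v^\times/p.
\end{equation}
By (a), no non-zero character is unramified outside $T_0$. Give each $v\in T_0$ a label $(\alpha_v,\beta_v)\in\PP$: use every element of $\PP$ twice, and label the remaining primes $(e_1,0)$.

\subsection*{Choosing the punctures}
\begin{lem}\label{lem:primes}
There are distinct admissible primes $q_1,\dots,q_d\notin T_0$ and characters $\chi_1,\dots,\chi_d$ such that, for each $j$:
\begin{enumerate}
\item $\chi_j$ is ramified at $q_j$ and unramified outside $T_0\cup\{q_j\}$;
\item for $v\in T_0$, the values $\chi_j(u_v)$ and $\chi_j(\pi_v)$ are the $j$th coordinates of $\alpha_v$ and $\beta_v$;
\item $\chi_j$ vanishes on $F_{q_i}^\times$ for $i\neq j$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $q_i$ and $\chi_i$ have been chosen for $i<j$, and put $T=T_0\cup\{q_1,\dots,q_{j-1}\}$. Conditions (2) and (3) prescribe homomorphisms $\varphi_v\colon F_v^\times\to\FF_p$ for $v\in T$. Let $\varphi\colon E_T\to\FF_p$ be their sum.

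If $\varphi$ were zero, (a) would give a character unramified outside $T_0$ with these local components. This character would be non-zero because the label $(e_j,0)$ occurs. Hence $\varphi\neq0$.

Let $q_j$ be any prime with Frobenius $\varphi$ as in (b). There is then a non-zero homomorphism $\OO_{q_j}^\times\to\FF_p$ which equals $-\varphi$ on $E_T$. By (a) we obtain a character $\chi_j$ which is ramified at $q_j$ and has the prescribed components at $T$. It remains to arrange that $q_j$ splits completely in the extension $M/F$ cut out by $\chi_1,\dots,\chi_{j-1}$.

Suppose first that $p$ is odd. The group $\Gal(F(\mu_p)/F)$ acts on $\Gal(N_T/F(\mu_p))$ through a non-trivial character. Thus $\Gal(N_T/F)$ has no quotient of order $p$, and $N_T\cap M=F$. Chebotarev's theorem gives the required prime.

Suppose now that $p=2$. Since the class number is odd, each $\chi_i$ with $i<j$ cuts out a field $F(\sqrt{c_i})$ with $c_i\in E_T$. So $M\subseteq N_T$, and we must check that $\varphi(c_i)=0$. As $\sqrt{-1}\in F$, the Hilbert symbol at $v\in T_0$ is alternating, and
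\[
  c_i=u_v^{\chi_i(\pi_v)}\pi_v^{\chi_i(u_v)}\quad\text{in }F_v^\times/2.
\]
It follows that
\[
  \varphi(c_i)=\sum_{v\in T_0}\bigl(\varphi_v(u_v)\chi_i(\pi_v)+\varphi_v(\pi_v)\chi_i(u_v)\bigr).
\]
Each summand depends only on the label of $v$, and it vanishes if $\beta_v=0$. Every other label occurs twice, so the sum is zero.
\end{proof}

\subsection*{The presentation}
Put $S=T_0\cup\{q_1,\dots,q_d\}$, and let $G_S$ be the Galois group of the maximal pro-$p$ extension of $F$ unramified outside $S$. By (a) and \eqref{eq:units} we have $d(G_S)=|S|-\nu=d$. So $(\chi_1,\dots,\chi_d)$ identifies $G_S/\Phi(G_S)$ with $V$. Choose $u_{q_j}$ and $\pi_{q_j}$ so that $\chi_j(u_{q_j})=1$ and $\chi_j(\pi_{q_j})=0$, and give $q_j$ the label $(e_j,0)$.

For $v\in S$, the maximal pro-$p$ Galois group of $F_v$ has generators $\tau_v,\sigma_v$ corresponding to $u_v,\pi_v$ under reciprocity. Here $\tau_v$ generates the inertia group, and the only relation is $\sigma_v\tau_v\sigma_v^{-1}=\tau_v^{Nv}$. By Lemma \ref{lem:primes}, the image of $(\tau_v,\sigma_v)$ in $V\times V$ is the label of $v$. Choose a minimal presentation $\Fr\to G_S$ and lift these elements to $\Fr$.

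We use the following theorem of Koch \cite[Chapter 11]{Koch}. Suppose that every $x\in F^\times$ which generates the $p$th power of a fractional ideal, and is a $p$th power in $F_v$ for all $v\in S$, is a $p$th power in $F$. Then the lifted local relations at the primes of $S$ normally generate the kernel of $\Fr\to G_S$. The hypothesis holds here: such an $x$ is a unit times a $p$th power, and \eqref{eq:units} applies.

\begin{proof}[Proof of Proposition \ref{prop:realize}]
Let $G=\Gal(\widetilde F/F)$ be the quotient of $G_S$ by the relations $\tau_v^p=1$ for $v\in S$. Since $Nv\equiv1\pmod p$, the local relation at $v$ becomes $[\tau_v,\sigma_v]=1$. This proves (1).

Since $\alpha_v\neq0$, each inertia group of $G$ above $S$ has order $p$ and meets $\Phi(G)$ trivially. So $\widetilde F/K$ is unramified. Conversely, $K_\infty/F$ is a Galois pro-$p$ extension, unramified outside $S$, whose inertia groups above $S$ have order $p$. Hence $K_\infty\subseteq\widetilde F$, which proves (2).
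\end{proof}

\section{The class groups of the layers}\label{sec:layers}

We now choose $\PP$ so that $G$ resembles a group of $5\times5$ matrices over a free algebra. Subgroups of finite index then give subrings of finite codimension, and a subring of codimension $s$ has only $O(s^2)$ generators.

\subsection*{The relations}
Fix an integer $g\geq10^6p$, and call $X_1,\dots,X_g$ \emph{letters}. Let $V$ have basis $x_{ij}(a)$, where $a$ is a letter and $i\neq j$ lie in $\{1,\dots,5\}$. Thus $d=20g$. Let $\PP$ consist of the following pairs, where $a$ and $b$ are letters:
\begin{enumerate}
\item[(P0)] $(x_{ij}(a),\,0)$;
\item[(P1)] $(x_{ij}(a),\,x_{kl}(b))$, for $j\neq k$ and $i\neq l$;
\item[(P2)] $(x_{ij}(a)+x_{ik}(a),\ x_{jl}(b)-x_{kl}(b))$, for distinct $i,j,k,l$;
\item[(P3)] for distinct $i,j,k,l$, the pair
\[
 \bigl(x_{ij}(a)+x_{il}(a)+x_{kj}(a)+x_{kl}(a),\ \ x_{ji}(b)-x_{jk}(b)-x_{li}(b)+x_{lk}(b)\bigr).
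\]
\end{enumerate}
We have $|\PP|\leq20g+400g^2+240g^2\leq660g^2$. Let $G$ and $K$ be given by Proposition \ref{prop:realize}.

\begin{lem}\label{lem:infinite}
The group $G$ is infinite and has exponential growth.
\end{lem}

\begin{proof}
Let $\alpha\mapsto\hat\alpha$ be the linear map $V\to M_5(\mm)$ sending $x_{ij}(a)$ to $aE_{ij}$. Multiplying matrix units shows that
\[
  \hat\alpha^2=\hat\alpha\hat\beta=\hat\beta\hat\alpha=0\qquad\text{for all }(\alpha,\beta)\in\PP.
\]
Choose a basis of $\Fr$ lifting the $x_{ij}(a)$, and send it to the matrices $1+aE_{ij}$ in $1+M_5(\mm/\mm^3)$. An element of $\Fr$ with image $\alpha\in V$ is sent to $1+\hat\alpha+y$, with $y\in M_5(\mm^2/\mm^3)$. Hence all the relators $\tau_v^p$ and $[\tau_v,\sigma_v]$ are sent to $1$.

By Lemma \ref{lem:lift}, the basis of $H^1(G,\FF_p)$ dual to the $x_{ij}(a)$ satisfies \eqref{eq:cup}. Moreover $r(G)\leq2|S|\leq2660pg^2$, so $200\,r(G)\leq g^3$. Theorem \ref{thm:criterion} applies with $n=5$.
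\end{proof}

\begin{lem}\label{lem:bound}
Let $H\subseteq G$ be an open subgroup of index $p^s$. Then
\[
  \log_p[G:[H,H]]\leq20g(g+1)\bigl(20(2g+1)s+1\bigr)^2.
\]
\end{lem}

We first deduce the main theorem.

\begin{thm}\label{thm:main}
For every prime $p$ there are infinitely many number fields $K$ with the following properties. The group $\Gal(K_\infty/K)$ is infinite and has exponential growth, and there is a constant $C$ such that
\[
  d_p(L)\leq\log_p h_p(L)\leq C\,(1+\log_p[L:K])^2
\]
for every layer $L$.
\end{thm}

\begin{proof}
We have $\Gal(K_\infty/K)=\Phi(G)$ and $s_m(\Phi(G))\geq s_m(G)-20g$. So the first assertion follows from Lemma \ref{lem:infinite}.

Let $L$ be a layer and $H=\Gal(K_\infty/L)$. Then $L_\infty=K_\infty$, so the $p$-class group of $L$ is $H/[H,H]$. Apply Lemma \ref{lem:bound} with $s=20g+\log_p[L:K]$. Finally, $[K:F]=p^{20g}$, so varying $g$ gives infinitely many fields.
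\end{proof}

\subsection*{Subrings and Lie subalgebras}
Let $R$ be the free associative $\FF_p$-algebra \emph{without unit} on the letters. Its basis is the set of non-empty words. For a subspace $W\subseteq R$, let $W^2$ be the span of the products of two elements of $W$.

\begin{lem}\label{lem:words}
If $W\subseteq R$ is a subalgebra of finite codimension $c$, then $\codim_RW^2\leq g(c+1)^2$.
\end{lem}

\begin{proof}
Order the words by length and then lexicographically. This is a well-ordering compatible with multiplication. The codimension of a subspace of $R$ is the number of non-empty words which are not the leading word of any of its elements.

Let $M$ be the set of leading words of $W$. Let $E$ be its complement in the set of all words, including the empty word, so that $|E|=c+1$. Every product of two words in $M$ is a leading word of $W^2$.

Let $w$ be a non-empty word which is not such a product. Let $u$ be its longest proper prefix lying in $E$, and write $w=uav$ with $a$ a letter. If $v$ is non-empty, then $ua\in M$ by maximality, and therefore $v\notin M$. In either case $u,v\in E$. So there are at most $g(c+1)^2$ such words $w$.
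\end{proof}

\begin{lem}\label{lem:lie}
Let $\LL$ be a Lie algebra over $\FF_p$ generated by $V$, with $[\alpha,\beta]=0$ for all $(\alpha,\beta)\in\PP$. Then the maps $a\mapsto x_{ij}(a)$ extend to linear maps $x_{ij}\colon R\to\LL$ with the following properties. Put $h_{ij}(u,v)=[x_{ij}(u),x_{ji}(v)]$. For distinct $i,j,k$ and $u,v,w\in R$,
\begin{align}
  [x_{ij}(u),x_{jk}(v)]&=x_{ik}(uv),\label{eq:mult}\\
  h_{ij}(u,vw)&=h_{ik}(uv,w)+h_{kj}(wu,v).\label{eq:diag}
\end{align}
Furthermore, $\LL$ is spanned by the elements $x_{ij}(u)$ and $h_{ij}(u,a)$, with $u\in R$ and $a$ a letter.
\end{lem}

\begin{proof}
The computation is carried out in Appendix \ref{app:comp}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:bound}]
The group $G$ is generated by the elements $\tau_v$, which have order $p$. Hence $G/\gamma_2(G)=V$, and each $\gamma_m(G)/\gamma_{m+1}(G)$ is a finite $\FF_p$-vector space. The Lie algebra
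\[
  \LL=\bigoplus_{m\geq1}\gamma_m(G)/\gamma_{m+1}(G)
\]
satisfies the hypotheses of Lemma \ref{lem:lie}, because $[\tau_v,\sigma_v]=1$.

For a closed subgroup $H'$, let $\gr H'\subseteq\LL$ be the direct sum of the images of the groups $H'\cap\gamma_m(G)$. It is a subalgebra of codimension $\log_p[G:H']$, finite or not. Put $\hh=\gr H$. Since $[\hh,\hh]\subseteq\gr[H,H]$, it suffices to bound the codimension of $[\hh,\hh]$ in $\LL$.

Define
\begin{align*}
  W&=\{u\in R: x_{ij}(u)\in\hh\text{ for all }i\neq j\},\\
  W_0&=\{u\in W: au,\,ua\in W\text{ for all letters }a\}.
\end{align*}
By \eqref{eq:mult}, $W$ is a subalgebra of $R$, and its codimension is at most $20s$. It follows that $W_0$ is a subalgebra of codimension at most $20(2g+1)s$.

Let $v,w\in W_0$ and let $a$ be a letter. Then $x_{ij}(vw)\in[\hh,\hh]$ by \eqref{eq:mult}. By \eqref{eq:diag},
\[
  h_{ij}(vw,a)=-h_{ji}(a,vw)=-h_{jk}(av,w)-h_{ki}(wa,v).
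\]
This also lies in $[\hh,\hh]$, since $av,w,wa,v\in W$.

By the last assertion of Lemma \ref{lem:lie}, the space $\LL/[\hh,\hh]$ is therefore spanned by the images of $20(g+1)$ linear maps defined on $R/W_0^2$. Lemma \ref{lem:words} now gives the stated bound.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection*{The exponent and the number of layers}

\begin{prop}\label{prop:sharp}
Let $K$ be any number field such that $\Gal(K_\infty/K)$ has exponential growth, and let $0<\varepsilon<1$. Then infinitely many Galois layers $L$ satisfy $d_p(L)\geq(\log_p[L:K])^{2-\varepsilon}$. In particular, for the fields of Theorem \ref{thm:main},
\[
  \limsup_{[L:K]\to\infty}\frac{\log d_p(L)}{\log\log[L:K]}=2.
\]
\end{prop}

\begin{proof}
For any finitely generated pro-$p$ group we have $\Phi(D_m)\subseteq D_{2m}$, and hence
\begin{equation}\label{eq:double}
  s_{2m}\leq s_m+d(D_m).
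\end{equation}
Suppose that $d(D_m)\leq s_m^{2-\varepsilon}$ for all large $m$. Then $\log s_{2^i}=O((2-\varepsilon)^i)$. Since $s_m$ is non-decreasing, this gives $\log s_m=o(m)$, contrary to exponential growth.
\end{proof}

\begin{cor}\label{cor:count}
Let $K$ and $C$ be as in Theorem \ref{thm:main}. There are at most $p^{Cm^3}$ layers of degree $p^m$ over $K$.
\end{cor}

\begin{proof}
Every layer is reached from $K$ by a chain of cyclic extensions of degree $p$. A layer of degree $p^i$ has at most $p^{C(1+i)^2}$ such extensions in $K_\infty$.
\end{proof}

\begin{remark}\label{rem:FM}
Suppose that an infinite tower satisfies $d_p(L)=o(\log[L:K])$. The same count gives $p^{o(m^2)}$ layers of degree at most $p^m$. By a theorem of Shalev \cite{Shalev}, the Galois group is then $p$-adic analytic, which the Fontaine--Mazur conjecture forbids. We do not know whether some infinite tower, necessarily of subexponential growth, admits an exponent smaller than $2$.
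\end{remark}

\subsection*{The Zassenhaus polynomials of the layers}

\begin{thm}\label{thm:GS}
Let $K$ be as in Theorem \ref{thm:main} and let $H$ be an open subgroup of $\Gal(K_\infty/K)$. Then no quotient of $H$ is a Golod--Shafarevich group, and the Zassenhaus polynomial of every finite presentation of $H$ is positive on $(0,1)$. In particular, $r(H)>d(H)^2/4$.
\end{thm}

The first assertion follows the idea of Jaikin-Zapirain's theorem cited in the introduction. The second also uses the exact exponent in Theorem \ref{thm:main}.

Let $Q$ be a quotient of $H$. By Theorem \ref{thm:main} there is a constant $C_1$ such that
\begin{equation}\label{eq:slow}
  d(N)\leq C_1(1+\log_p[Q:N])^2\qquad\text{for all open }N\subseteq Q.
\end{equation}
Fix a presentation of $Q$ with $d$ generators, finitely many relators of each degree, and Zassenhaus series $Z$. Put $D_m=D_m(Q)$ and $\ell_m=\dim D_m/D_{m+1}$.

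Let $N$ be one of the groups $D_m$, or the trivial group $D_\infty$. Filter $M=\FF_p[[Q/N]]$ by the powers of its augmentation ideal $I$. By the theorems of Jennings and Quillen (see \cite{Quillen}), $\gr M$ is the restricted enveloping algebra of $\bigoplus_{j<m}D_j/D_{j+1}$. Its Hilbert series is
\begin{equation}\label{eq:jennings}
  P_N(t)=\prod_{j<m}\Bigl(\frac{1-t^{pj}}{1-t^j}\Bigr)^{\ell_j}.
\end{equation}
We write $P$ for $P_{D_\infty}$. If $Q$ is infinite, then $P$ has radius of convergence $1/\lambda(Q)$.

The Fox derivatives give a complex of left $M$-modules
\[
  \prod_rM\xrightarrow{\ \partial\ }M^d\to M\to\FF_p\to0.
\]
It is exact at $M$ and at $\FF_p$, and its homology at $M^d$ is $H_1(N,\FF_p)$. It is a filtered complex if the basis vectors of $M^d$ have degree $1$ and the basis vector indexed by $r$ has degree $\deg r$. Let $\kappa_N(t)=\sum_jk_jt^j$ be the Hilbert series of the kernel of $\gr\partial$.

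\begin{lem}\label{lem:fox}
If $t\in(0,1)$ and both $Z(t)$ and $P_N(t)$ converge, then
\[
  d(N)-1\geq-Z(t)P_N(t)+(1-t)\kappa_N(t).
\]
If $\kappa_{D_\infty}=0$, then $ZP=1$.
\end{lem}

\begin{proof}
Put $b_j=\dim M/I^j$, with $b_j=0$ for $j\leq0$. For $j\geq1$, divide the complex by its part of degree at least $j$. Since $(I^{j-1})^d$ maps onto $I^j$, the homology at the $M^d$ term is a quotient of $H_1(N,\FF_p)$. The kernel of the truncated map $\partial$ has dimension at least $k_{j-1}$. Hence
\[
  db_{j-1}-(b_j-1)\leq\sum_rb_{j-\deg r}-k_{j-1}+d(N).
\]
Multiply by $(1-t)t^{j-1}$ and sum over $j$. If $N$ is trivial and $\gr\partial$ is injective, then the truncated complexes are exact and all these inequalities are equalities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GS}]
Suppose that $Z(t_0)\leq0$ for some $t_0\in(0,1)$, and that the presentation is finite if $Z(t_0)=0$. We derive a contradiction in each of three cases.

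\emph{Case 1: $Z(t_0)<0$.} Put $f=-Z$. Then $f$ is positive at $t_0$ and at some $t_1\in(0,t_0)$. By Lemma \ref{lem:fox},
\begin{equation}\label{eq:gain}
  d(N)-1\geq f(t)P_N(t)
\end{equation}
for $0<t\leq t_0$, whenever $P_N(t)$ converges. Taking $N$ trivial shows that $P(t_1)$ diverges. So there is a $c>1$ such that $\ell_jt_0^j\geq c^j$ for infinitely many $j$. For these $j$,
\[
  d(D_{j+1})\geq f(t_0)(1+t_0^j)^{\ell_j}\geq f(t_0)\,2^{c^j}.
\]
But $\log_p[Q:D_{j+1}]\leq d+\dots+d^j$, and this contradicts \eqref{eq:slow}.

\emph{Case 2: $Z(t_0)=0$ and $\kappa_{D_\infty}\neq0$.} Choose a non-zero homogeneous element $\xi$ of the kernel of $\gr\partial$ for $N=D_\infty$, and let $e$ be its degree. Now let $N=D_m$ with $e<m\leq\infty$. Let $U\subseteq\gr M$ be the unital subalgebra generated by the spaces $D_j/D_{j+1}$ with $e<j<m$. Its Hilbert series is $P_N/P_{D_{e+1}}$.

By the Poincar\'e--Birkhoff--Witt theorem, $\gr M$ is a free left $U$-module on the restricted ordered monomials in a homogeneous basis of $\bigoplus_{j\leq e}D_j/D_{j+1}$. The coordinates of $\xi$ have degree less than $e$, so they are $\FF_p$-linear combinations of these monomials. Therefore $U\xi$ is free of rank one, and
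\[
  \kappa_N(t)\geq t^eP_N(t)/P_{D_{e+1}}(t).
\]
So \eqref{eq:gain} holds for these $N$ with $f(t)=-Z(t)+(1-t)t^e/P_{D_{e+1}}(t)$. Since $f(t_0)>0$, the argument of Case 1 applies.

\emph{Case 3: $Z(t_0)=0$ and $\kappa_{D_\infty}=0$.} Now $P=1/Z$. Hence $\lambda=\lambda(Q)\geq1/t_0>1$, and $Z(t)=\prod_i(1-z_it)$ with $|z_i|\leq\lambda$. The logarithmic derivative of \eqref{eq:jennings} gives
\[
  \sum_{j\mid m}j\ell_j-\sum_{pj\mid m}pj\ell_j=\sum_iz_i^m.
\]
Since $\ell_j=O(\lambda^{3j/2})$, the second sum is $o(\lambda^m)$. It follows that $\ell_m=O(\lambda^m/m)$, and so $s_m=s_m(Q)=o(\lambda^m)$.

By \eqref{eq:double} and \eqref{eq:slow} there is a constant $C_2\geq1$ with $s_{2k}\leq C_2s_k^2$ for all $k\geq2$. Choose $k_0\geq2$ such that $C_2s_k\leq\lambda^{k-1}/2$ for $k\geq k_0$. Given $m\geq k_0$, choose $i\geq0$ with $k_0\leq m/2^i<2k_0$, and put $k=\lceil m/2^i\rceil$. Then
\[
  s_m\leq s_{2^ik}\leq(C_2s_k)^{2^i}\leq\lambda^m\,2^{-m/(2k_0)}.
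\]
This contradicts the definition of $\lambda$, and the first two assertions follow.

For the last one, note that a minimal presentation of $H$ has $Z(t)\leq1-d(H)t+r(H)t^2$ on $(0,1)$. If $d(H)\geq3$, take $t=2/d(H)$. If $d(H)$ is $1$ or $2$, then $r(H)\geq d(H)>d(H)^2/4$, since $H/[H,H]$ is finite.
\end{proof}

\appendix

\section{Computations}\label{app:comp}

We prove Lemma \ref{lem:lie}. Throughout, $a,b$ are letters, $u,v,w$ are non-empty words, and $|w|$ is the length of $w$.

\subsection*{Degree two}
The pairs (P1) give $[x_{ij}(a),x_{kl}(b)]=0$ for $j\neq k$ and $i\neq l$. Given this, the pairs (P2) say that for $i\neq l$ the bracket $[x_{ij}(a),x_{jl}(b)]$ does not depend on $j\notin\{i,l\}$. We call it $x_{il}(ab)$.

For (P3), put $\epsilon_i=\epsilon_j=1$ and $\epsilon_k=\epsilon_l=-1$. The relation reads
\[
  \sum_{r,r'\in\{i,k\}}\ \sum_{c,c'\in\{j,l\}}\epsilon_{c'}\epsilon_{r'}\,[x_{rc}(a),x_{c'r'}(b)]=0.
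\]
The terms with $c\neq c'$ and $r\neq r'$ vanish. Those with $c=c'$ and $r\neq r'$ cancel on summing over $c$. Those with $r=r'$ and $c\neq c'$ cancel on summing over $r$. What remains is
\begin{equation}\label{eq:square}
  h_{ij}(a,b)=h_{il}(a,b)+h_{kj}(a,b)-h_{kl}(a,b).
\end{equation}

\subsection*{The elements $x_{ij}(w)$}
By induction on $m$, we define $x_{ij}(w)$ for $|w|\leq m$ so that \eqref{eq:mult} and
\begin{equation}\label{eq:commute}
  [x_{ij}(u),x_{kl}(v)]=0\qquad(j\neq k,\ i\neq l)
\end{equation}
hold whenever $|uv|\leq m$. The case $m=2$ was just treated, so let $m\geq3$.

Fix $i\neq l$ and a word $w$ of length $m$. For $1\leq s<m$ and $j\notin\{i,l\}$, put $y(s,j)=[x_{ij}(u),x_{jl}(v)]$, where $w=uv$ and $|u|=s$. Let $s<s'$ and $j\neq k$, with $j,k\notin\{i,l\}$. Write $w=w_1w_2w_3$ with $|w_1|=s$ and $|w_1w_2|=s'$. By induction, $x_{ij}(w_1)$ commutes with $x_{kl}(w_3)$. So the Jacobi identity gives
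\[
  y(s',k)=[[x_{ij}(w_1),x_{jk}(w_2)],x_{kl}(w_3)]
  =[x_{ij}(w_1),[x_{jk}(w_2),x_{kl}(w_3)]]=y(s,j).
\]
There are at least two values of $s$ and exactly three values of $j$. These equalities therefore show that all the $y(s,j)$ coincide. Define $x_{il}(w)$ to be their common value. This proves \eqref{eq:mult} in degree $m$.

To prove \eqref{eq:commute} in degree $m$, we may assume by antisymmetry that $v=v_1v_2$ with $v_1,v_2$ non-empty. Choose an index $c\notin\{i,j,k,l\}$. Then $x_{kl}(v)=[x_{kc}(v_1),x_{cl}(v_2)]$, and $x_{ij}(u)$ commutes with both factors by induction.

Extend the maps $x_{ij}$ linearly to $R$. Equation \eqref{eq:diag} follows from
\begin{align*}
  h_{ij}(u,vw)&=[x_{ij}(u),[x_{jk}(v),x_{ki}(w)]]\\
  &=[x_{ik}(uv),x_{ki}(w)]-[x_{jk}(v),x_{kj}(wu)].
\end{align*}

\subsection*{Spanning}
We show that the span of all $x_{ij}(u)$ and $h_{ij}(u,v)$ is stable under bracketing with each generator $x_{kl}(a)$. It is then equal to $\LL$. For $x_{ij}(u)$ this follows from \eqref{eq:mult}, \eqref{eq:commute} and the definition of $h_{ij}$. For $h_{ij}(u,v)$ we have
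\[
  [h_{ij}(u,v),x_{kl}(a)]=[x_{ij}(u),[x_{ji}(v),x_{kl}(a)]]-[x_{ji}(v),[x_{ij}(u),x_{kl}(a)]].
\]

Suppose that $\{i,j\}\neq\{k,l\}$. By \eqref{eq:mult} and \eqref{eq:commute}, the first term is $x_{kl}(uva)$ if $i=k$, it is $x_{kl}(avu)$ if $j=l$, and it is zero otherwise. The second term is of the same form, with $(i,u)$ and $(j,v)$ interchanged.

Suppose that $\{i,j\}=\{k,l\}$. Then $h_{ij}(u,v)$ is a linear combination of elements $h_{i'j'}(u',v')$ with $\{i',j'\}\neq\{i,j\}$. This follows from \eqref{eq:square} if $u$ and $v$ are both letters. Otherwise it follows from \eqref{eq:diag} and the identity $h_{ij}(u,v)=-h_{ji}(v,u)$. So we are reduced to the previous case.

Finally, by \eqref{eq:diag} and induction on $|v|$, every $h_{ij}(u,v)$ is a sum of such elements whose second argument is a letter. This completes the proof of Lemma \ref{lem:lie}.\qed

\end{document}
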